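\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\title{On a construction of non-Moishezon twistor spaces over a homotopy $3\mathbf P^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ol}{\overline}
\newcommand{\D}{\mathscr D}
\newcommand{\HH}{\mathscr H}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\proofend}{\hfill$\square$}
\newcommand{\vsp}{\vspace{3mm}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\begin{document}

\begin{abstract}
We construct self-dual metrics of negative scalar curvature on closed 4-manifolds homeomorphic to the connected sum of three complex projective planes. Their twistor spaces contain no divisors, whereas a metric of positive scalar curvature on such a manifold always has a Moishezon twistor space. The metrics are obtained by closing up the four cusps of Hirzebruch's ball quotient with monopoles and Dehn fillings. The obstruction to this gluing is controlled by a single automorphic form, and we cancel it by moving the monopoles.
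\end{abstract}

\maketitle

\section{Introduction}
Y.\,S.\,Poon \cite{P86,P92} and B.\,Kreussler--H.\,Kurke \cite{KK} determined the twistor spaces of self-dual metrics on $n\mathbf P^2$, $n\le3$, under the assumption that the scalar curvature is positive. All of them are Moishezon. So are the twistor spaces of the metrics of C.\,LeBrun \cite{LB} and D.\,Joyce \cite{J} for arbitrary $n$, which have been analyzed, and in some cases rebuilt, by means of linear systems of divisors \cite{F,Hon}. It has remained open whether the positivity assumption is needed when $1\le n\le 3$; see for instance the introduction of \cite{HK}. For $n\ge5$, self-dual metrics of negative scalar curvature have been reached by deforming positive ones through a scalar-flat metric \cite{LM}. This is impossible for $n\le3$, because any self-dual metric on a manifold homeomorphic to $n\mathbf P^2$ satisfies
\begin{equation}\label{GB}
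\frac1{4\pi^2}\int\Big(\frac{\mathrm{Scal}^2}{24}-\frac{|\Ric_0|^2}2\Big)=4-n .
\end{equation}
In this paper we shall show that negative metrics nevertheless exist in this range.

\begin{thm}\label{main}
There exist closed smooth 4-manifolds homeomorphic to $3\mathbf P^2$ which carry self-dual metrics of negative scalar curvature. There are infinitely many such self-dual manifolds up to conformal equivalence.
\end{thm}

\begin{cor}\label{cor}
(i) The twistor spaces of these metrics contain no divisors, and hence have algebraic dimension zero. They are diffeomorphic to the Moishezon twistor spaces over $3\mathbf P^2$.
(ii) Either the moduli space of self-dual conformal structures on $3\mathbf P^2$ is disconnected, or $3\mathbf P^2$ has an exotic smooth structure.
\end{cor}

We do not know whether our manifolds are diffeomorphic to $3\mathbf P^2$, and we obtain nothing for $n=1,2$.

The starting point is a complex hyperbolic surface $X$ with four cusps found by F.\,Hirzebruch \cite{Hi}. It is self-dual, and its cusps are special cases of LeBrun's hyperbolic ansatz. In Section 2, after recalling the necessary results in \S2.1, we show in \S2.2 that the relevant obstruction space of $X$ is spanned by at most one automorphic form and its conjugate (Theorem \ref{thm-obs}). In \S2.3 we prove that the first Fourier coefficient of this form is non-zero (Theorem \ref{thm-four}).

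Section 3 contains the construction (Step 1--Step 6). We place one monopole far out in each cusp. Beyond it the cusp is asymptotic to a flat circle bundle over a real hyperbolic cusp, which we close by a Dehn filling. The fillings contribute to the obstruction, and Theorem \ref{thm-four} allows us to cancel their contribution by adjusting the heights of two monopoles.

Several ingredients come from earlier work. The local models are LeBrun's \cite{LB}. Monopoles were used to change the degree of a collapsing nilmanifold by Hein--Sun--Viaclovsky--Zhang \cite{HSVZ}. The Dehn filling follows Thurston and Anderson \cite{An}; for a negative result on Einstein fillings of complex hyperbolic cusps by disc bundles see \cite{DG}. The perturbation scheme goes back to Floer \cite{Fl}. The arguments of \S2.3 adapt two ideas from automorphic forms, namely the link between periods and Fourier coefficients \cite{GRS} and the recursion for spherical Whittaker functions \cite{CS}.

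\vsp\noindent
{\bf Notations and Conventions.}
A metric is self-dual if its Weyl component $W^-$, a section of $S^2_0\Lambda^-$, vanishes. The linearization of $W^-$ is denoted by $\D$, the bundles of nearby metrics being identified by the positive symmetric isometry between them. The adjoint $\D^*$ has injective symbol. At a self-dual metric $g$, the operator $\D$ is conformally covariant, it annihilates multiples and Lie derivatives of $g$, and $\D^*U$ is a constant multiple of $\delta\delta U+\frac12\Ric\cdot\, U$, where $\delta$ is the divergence. If $z$ is a function with compact level sets, the {\em flux} $B_z(U,k)$ is the boundary term in Green's formula
$$
\int_{a\le z\le b}\langle \D^*U,k\rangle-\langle U,\D k\rangle=B_b(U,k)-B_a(U,k).
$$
When $\D^*U=0$ and $\D k=0$ we write it as $B(U,k)$. Pairings are complex bilinear. The symbols $\lesssim$ and $\asymp$ hide uniform constants. The letters $c$ and $N$ denote small and large positive constants which may change from line to line.

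\section{The obstruction space of Hirzebruch's surface}

\subsection{Review of known results on the surface and its cusps}
Let $v_0=1,v_1,v_2,v_3$ be the standard basis of the quaternions, $\mathfrak h$ the Hurwitz order, $\omega=(-v_0+v_1+v_2+v_3)/2$, and $\mathcal O=\mathbf Z[\omega]\subset\mathbf C$. Under right multiplication $\mathfrak h$ is a free $\mathcal O$-module, and any two of the $v_j$ form a basis. So the abelian surface $A=(\mathfrak h\otimes\mathbf R)/\mathfrak h$ contains four elliptic curves $E_j=v_j\mathbf C/v_j\mathcal O$, which meet only at the origin. Let $\ol X$ be the blow-up of $A$ at the origin, $C$ the exceptional curve, $D_j$ the strict transform of $E_j$, $D=\sum D_j$ and $X=\ol X\setminus D$.

Let $G_0$ be the group generated by the left multiplications by $Q_8=\{\pm v_j\}$ and by the map $\mathsf r:x\mapsto\omega x\omega^{-1}$, which fixes $E_0$ pointwise. It is a binary tetrahedral group. Hence it is generated by the conjugates of $\mathsf r$, and its commutator subgroup is $Q_8$. Together with the scalar $\omega$ it generates a group $G$ of order 72 acting effectively on $X$. We write $\iota\in G_0$ for $-1$.

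\begin{prop}\label{prop-H}
(i) \cite{Hi,Hol,DS} The surface $X$ is a quotient of the ball by a torsion-free arithmetic lattice with unipotent cusp groups. Its Euler number is one and $\ol X$ is its toroidal compactification.
(ii) \cite{St} A non-uniform arithmetic lattice in $PU(2,1)$ of Euler number $1/72$ is the Eisenstein--Picard group or its sister. In particular the lattice $\Gamma$ of the orbifold $X/G$ has the form $\mathbf G(\mathbf Q)\cap\mathbf K$, where $\mathbf G$ is the quasi-split projective unitary group in three variables for $\mathbf Q(\omega)$, and $\mathbf K=\prod\mathbf K_p$ is a product of special maximal compact subgroups.
\end{prop}

Next consider a metric on a circle bundle over a Riemannian 3-manifold of the form
\begin{equation}\label{ansatz}
g=h+V^{-2}\theta^2,
\end{equation}
where $V>0$ and $\theta$ is a connection form. Put $e^0=\theta/V$ and let $e^1,e^2,e^3$ be an orthonormal coframe of $h$. We identify $\Lambda^-$ with the cotangent bundle of the base by $\Sigma_i=e^0\wedge e^i-*e^i\leftrightarrow e^i$.

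\begin{prop}\label{prop-JT}{\rm(\cite{JT}, \cite[\S4]{CP})}
Define a 1-form $\alpha$ by $*d\theta=dV+V\alpha$. Then $W^-(g)$ is a non-zero constant multiple of the trace-free Ricci tensor of the Weyl structure determined by $(h,\alpha)$, namely of $\Ric_0(h)\pm(\nabla\alpha)_0+O(|\alpha|^2)$. Here the subscript $0$ means the symmetric trace-free part.
\end{prop}

In particular $g$ is self-dual if $h$ is hyperbolic and $d\theta=*dV$. This is LeBrun's ansatz.

Let $\Lambda$ be the real multiple of $\mathcal O$ of covolume $\pi$, and put $T=\mathbf C/\Lambda$ with coordinate $\zeta=x+iy$. On each cusp the complex hyperbolic metric $g_X$, of scalar curvature $-24$, has the form \eqref{ansatz} over $T\times[z_1,\infty)$ with
\begin{equation}\label{cusp}
h=z^{-2}(|d\zeta|^2+dz^2),\qquad V=z^2,\qquad \theta=\theta_0,\qquad d\theta_0=2\,dx\wedge dy .
\end{equation}
Here $C=\{\zeta=0\}$, and $\iota$ and $\omega$ act by $\zeta\mapsto-\zeta$ and $\zeta\mapsto\omega\zeta$. We identify the four cusps by left multiplication by the $v_j$. For the coframe $(e^1,e^2,e^3)=(dx,dy,dz)/z$, the K\"ahler form is $e^0\wedge e^3+e^1\wedge e^2$, and
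\begin{equation}\label{conn}
\nabla\Sigma_1=2e^1\Sigma_3-e^0\Sigma_2,\quad
\nabla\Sigma_2=2e^2\Sigma_3+e^0\Sigma_1,\quad
\nabla\Sigma_3=-2e^1\Sigma_1-2e^2\Sigma_2 .
\end{equation}

We also need the {\em flat cusp}. It has the same $h$, but $V$ is constant and $\theta$ is flat with holonomy in $\{\pm1\}$. On either cusp, a tensor is called {\em radial} if its components depend only on $z$. Averaging the components over the level sets of $z$ gives a decomposition $U=U^{\rm rad}+U^\perp$, which commutes with $\nabla$ and $\D^*$. We write $\vol(z)$ for the volume of a level set.

For a complex function $p(z)$, let $k[p]$ be the first variation of $g$ under $d\zeta\mapsto d\zeta+p\,d\ol\zeta$. Let $k_V$ be the variation given by $\dot V=1$. Consider the six radial tensors
\begin{equation}\label{six}
k[1],\quad k[i],\quad k_V,\quad \mathcal L_{\partial_z}g,\quad k[z^2],\quad k[iz^2].
\end{equation}
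They are annihilated by $\D$. For the last two, this is because the metric
\begin{equation}\label{hq}
h_q=z^{-2}\big(|d\zeta+qz^2d\ol\zeta|^2+dz^2\big)
\end{equation}
is hyperbolic for every $q\in\mathbf C$.

\begin{lemma}\label{lem-cusp}
On either cusp the following hold if $z_1$ is large.
(i) If $U$ is radial and $\iota$-invariant, then
$\vol(z)(|U|+|\nabla U|)\asymp\sum_k|B_z(U,k)|/|k|$,
where $k$ runs over \eqref{six}.
(ii) Put $\mu=\min(z,\sqrt V)$. If $U^{\rm rad}=0$ and $U$ has compact support in $\{\mu\ge z_1\}$, then
$$
\sum_{l=0}^2\|e^\phi\mu^{2-l}\nabla^lU\|_{L^2}\lesssim\|e^\phi\D^*U\|_{L^2}
$$
for every function $\phi(z)$ with $|\nabla\phi|\le c\mu$ and $|\nabla^2\phi|\le c\mu^2$.
\end{lemma}

\noindent Proof.
A section as in (i) has the three components $U_{11}-U_{22}$, $U_{12}$, $U_{33}$. The symbol of $\D$ at $dz$ maps the three-dimensional space of values of $(p,\dot V)$ isomorphically onto these. So on such variations $\D$ is a regular second order system of three ordinary differential equations. Modulo multiples of $g$, the tensors \eqref{six} are a basis of its solutions. The boundary form of a regular system is a perfect pairing of 1-jets. This gives (i), with uniform constants because the cusps are locally homogeneous.

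The first eigenvalue of a level set is $\gtrsim\mu^2$. Therefore $\|\mu S\|\lesssim\|\nabla S\|+\|S\|$ for every tensor $S$ without radial part. We apply this to $\mu U$ and $\nabla U$, and use the elliptic estimate $\|\nabla^2U\|\lesssim\|\D^*U\|+\|U\|$, which is uniform on local covers. For large $z_1$ the lower order terms are absorbed, and (ii) follows for $\phi=0$. For the general case apply this to $e^\phi U$ and absorb the commutator.
\proofend

\subsection{The dimension of the obstruction space}
Fix $\beta=1/100$. Let $\HH$ be the space of $\iota$-invariant complex sections $U$ of $S^2_0\Lambda^-$ on $X$ such that $\D^*U=0$ and $\int z^{2\beta-4}|U|^2<\infty$ on the cusps. Put
$$\Sigma=\Sigma_1-i\Sigma_2=(e^0+ie^3)\wedge(e^1-ie^2).$$
In this subsection we prove the following.

\begin{thm}\label{thm-obs}
Either $\HH=0$, or $\HH$ has a basis $\{U_X,\ol U_X\}$ with the following properties.
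(i) On each cusp $U_X=z^2\Sigma^2+O(e^{-cz})$.
(ii) $U_X$ is $G_0$-invariant, and $\omega$ multiplies it by a primitive cube root of unity.
(iii) The $\Lambda^-$-valued 1-form $\delta U_X$ has type $(0,1)$, and $\nabla^*\nabla U_X=16U_X$.
\end{thm}

For the proof we compute some coherent cohomology of $\ol X$. Put $\Omega=\Omega^1_{\ol X}(\log D)$, $L=\det\Omega=\mathscr O(C+D)$ and $F_n=S^n\Omega\otimes L^{-1}$.

\begin{lemma}\label{lem-coh}
For $n=2,3$ the map $H^1(\ol X,F_n(-D))\to H^1(\ol X,F_n)$ is zero.
\end{lemma}

\noindent Proof.
Let $(\zeta,w_j)$ be linear coordinates on $A$ such that $w_j$ induces an isomorphism $A/E_j\simeq\mathbf C/\mathcal O$. The bundle $L|_{D_j}$ is trivial. Since $D_j^2\neq0$, the bundle $\Omega|_{D_j}$ is the non-split extension of $\mathscr O$ by $\mathscr O$. Hence $H^0(D_j,S^n\Omega)$ is spanned by $d\zeta^n$.

We first show that
\begin{equation}\label{van}
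H^0(S^2\Omega(-D))=0,\qquad H^0(F_3)=0 .
\end{equation}
Regard a section $S$ of one of these sheaves as a meromorphic symmetric tensor of degree $n$ on $A$. Near $C\cap D_j$ a frame of $\Omega$ is $d\zeta$, $d\log(w_j/\zeta)$. From this, and from the description of $H^0(D_j,S^3\Omega)$ when $n=3$, the polar part of $S$ along $E_j$ has the form $c_j(\zeta)\,dw_j^n/w_j$. Here $c_j$ is an elliptic function with at most a simple pole at the origin and no other pole, so it is constant.

Let $\mathsf Z$ be the Weierstrass zeta function of $\mathcal O$. By the hexagonal symmetry its quasi-periods are given by a non-zero antilinear function. The tensor $S-\sum c_j\mathsf Z(w_j)dw_j^n$ is entire on $\mathbf C^2$ with periodic derivatives, so it is affine. Its quasi-periods are then both linear and antilinear, and therefore $\sum c_j\ol w_j\,dw_j^n=0$. Any three of the $dw_j^n$ are linearly independent. Evaluating on the lines $w_j=0$ we find that all $c_j$ vanish. Thus $S$ is a constant binary form. For $n=2$ it vanishes on the four vectors $v_j$. For $n=3$ it vanishes on every vector, as $S$ vanishes along $C$. This proves \eqref{van}. In particular $H^0(F_2)=0$.

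Next let $S\in H^0(S^2\Omega)$. The involution $\iota$ splits $\Omega|_C$, and the normal component of $S|_C$ is a section of $\mathscr O_C(2)$, that is, a binary quadratic form. After subtracting this constant form, $S|_{D_j}$ is a multiple of $d\zeta^2$ which vanishes at $C\cap D_j$. So $S=0$ by \eqref{van}. Hence $h^0(S^2\Omega)=3$.

We have $L^2=L\cdot K_{\ol X}=3$, $c_2(\Omega)=1$ and $\chi(\mathscr O_{\ol X})=0$. The Riemann--Roch formula gives $\chi(F_2(-D))=-1$ and $\chi(F_3(-D))=-4$. By Serre duality $h^2(F_2(-D))=h^0(S^2\Omega)=3$ and $h^2(F_3(-D))=h^0(F_3)=0$. So $h^1(F_n(-D))=4$ in both cases. As $H^0(F_n)=0$, the connecting map from $H^0(D,F_n)=\mathbf C^4$ to $H^1(F_n(-D))$ is injective, hence bijective. The lemma follows.
\proofend

\vsp
The Dolbeault complexes of rapidly decreasing forms and of slowly increasing forms on $X$ compute the cohomology of $F_n(-D)$ and of $F_n$ respectively \cite[\S2]{Ha}. So by Lemma \ref{lem-coh}, a rapidly decreasing $\ol\partial$-closed $(0,1)$-form with values in $F_2$ or $F_3$ is $\ol\partial$ of a slowly increasing section. Integrating by parts we obtain:

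\vsp\noindent
$(*)$ {\em A rapidly decreasing $(0,1)$-form with values in $F_2$ or $F_3$ which is annihilated by $\ol\partial$ and $\ol\partial^*$ is zero.}

\vsp\noindent
{\bf Proof of Theorem \ref{thm-obs}.}
Let $U\in\HH$. We apply Lemma \ref{lem-cusp} (ii) to cut-offs of $U^\perp$, with $\phi=cz$ up to an arbitrarily large height and $e^\phi$ proportional to $z^{\beta-2}$ beyond it. It follows that $U^\perp$ and all its derivatives are $O(e^{-cz})$. The flux of $U$ against each of the first four tensors in \eqref{six} is zero. Otherwise $|U^{\rm rad}|+|\nabla U^{\rm rad}|\gtrsim z^4$, which contradicts the integrability of $U$ and, by elliptic estimates, of $\nabla U$. By Lemma \ref{lem-cusp} (i), $U^{\rm rad}$ is then determined by the last two fluxes. Their behaviour under dilations and rotations shows that on the $j$-th cusp
$$U^{\rm rad}=z^2\big(c_j\Sigma^2+c_j'\ol\Sigma^2\big).$$

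Locally the spinor bundles satisfy $\mathbb S^+=K_X^{1/2}\oplus K_X^{-1/2}$ and $\Lambda^{0,1}=\mathbb S^-\otimes K_X^{-1/2}$. Thus $U$ is a section of $S^4\mathbb S^-\subset\Lambda^{0,1}\otimes F_3$, and $\delta U=0$ means $\ol\partial U=\ol\partial^*U=0$. In general write $\delta U=\eta+\ol{\eta'}$, where $\eta,\eta'$ are sections of $S^3\mathbb S^-\otimes K_X^{-1/2}\subset\Lambda^{0,1}\otimes F_2$. The twisted Dirac operator, acting on a factor $\mathbb S^-$, sends $\delta U$ to $\delta\delta U$; its other component is a curvature term which vanishes because $W^-=0$. As $g_X$ is Einstein, $\delta\delta U=0$. So $\eta$ and $\eta'$ are annihilated by $\ol\partial$ and $\ol\partial^*$. If all $c_j$ and $c_j'$ vanish, $(*)$ gives first $\delta U=0$ and then $U=0$.

By the Weitzenb\"ock formula, a section with $\delta U=0$ satisfies $\nabla^*\nabla U=12U$. On the other hand \eqref{conn} gives
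$$\nabla^*\nabla(z^a\Sigma^2)=(12+4a-a^2)z^a\Sigma^2 .$$
So $\delta(z^2\Sigma^2)\neq0$. By its weight under rotations, it is a multiple of $z^2(e^1-ie^2)\otimes\Sigma$, which has type $(0,1)$. Now pair $\eta$ with a constant quadratic differential $S$ on $A$, viewed as a holomorphic section of $K_X\otimes F_2$. The result is a closed $(2,1)$-form, and Stokes' theorem gives $\sum c_jS(v_j,v_j)=0$. Hence $\sum c_jv_j^2=0$ in $S^2\mathbf C^2$. The four squares span $S^2\mathbf C^2$, and their sum is zero because $Q_8$ has no invariants there. So all $c_j$ are equal, and likewise all $c_j'$.

Thus $U\mapsto(c_0,c_0')$ embeds $\HH$ in $\mathbf C^2$. The group $G_0$ acts trivially on the target, $\omega$ acts on the two factors by the two primitive cube roots of unity, and conjugation exchanges the factors. This gives the dichotomy, (i) and (ii). For $U_X$ the form $\eta'$ is rapidly decreasing, so it vanishes by $(*)$. Finally $\nabla^*\nabla$ preserves $\HH$, since it is an affine function of the Casimir operator. Its eigenvalue on $U_X$ is read off from the radial part.
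\proofend

\subsection{The Fourier coefficients of the obstruction}
In this subsection we suppose $\HH\neq0$. Let $\Lambda^*$ be the lattice of vectors $m$ with $m\cdot\Lambda\subset2\pi\mathbf Z$, and let $I_1,K_1$ be the modified Bessel functions. For $m\ne0$, the harmonic functions of $h$ of the form $f(z)e^{im\cdot\zeta}$ are given by $f=zI_1(|m|z)$ and $f=zK_1(|m|z)$. Let $k_m$ be the variation of \eqref{cusp} with
$$\dot V=zI_1(|m|z)e^{-im\cdot\zeta},\qquad d\dot\theta=*d\dot V,$$
where $\dot\theta$ has the same frequency as $\dot V$. Then $\D k_m=0$. We put $a_m=B(U_X,k_m)$. By Theorem \ref{thm-obs} (ii), this number is the same at all four cusps, $a_{-m}=a_m$, and $a_{\omega m}=\omega^{\pm1}a_m$ with a fixed sign.

\begin{thm}\label{thm-four}
If $m$ is a shortest non-zero vector of $\Lambda^*$, then $a_m\neq0$.
\end{thm}

The covering of $X$ which corresponds to a cusp group is the circle bundle \eqref{cusp} over the whole of $T\times(0,\infty)$. We lift $U_X$ to it and average over the circles. Write the result as $z^2\Sigma^2+\sum_{m\neq0}U_m$, where $U_m$ has frequency $m$. Each $U_m$ decays exponentially, is annihilated by $\D^*$, and has the properties in Theorem \ref{thm-obs} (iii).

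\begin{lemma}\label{lem-gen}
Some $U_m$ with $m\ne0$ is non-zero.
\end{lemma}

\noindent Proof.
The four-punctured sphere $C^\circ=C\setminus D$ is totally geodesic, being fixed by $\iota$. Let $N_C$ be the normal bundle of $C$. The bundle $T_C(-D)\otimes N_C^{-2}$ has degree zero, so it has a nowhere vanishing holomorphic section $\varphi$. The group $G_0$ acts on $\varphi$ by a character, so $\varphi$ is $Q_8$-invariant. Along a cusp, $\varphi$ is a holomorphic function times $\xi\otimes d\zeta^2$, where $\xi$ is the holomorphic vector field of the circle action. This last tensor has constant norm. So the bundle is flat, $\log|\varphi|$ is a bounded harmonic function on $C^\circ$, and the holomorphic function is constant.

The form $\Sigma$ spans $T_C^*\otimes N_C\subset\Lambda^-\otimes\mathbf C$. Contracting the $(T_C^*\otimes N_C)^2$-component of $U_X$ with $\varphi$, we get a $Q_8$-invariant $(1,0)$-form $\sigma$ on $C^\circ$. Up to exponentially small terms, $\sigma$ is a non-zero multiple of $\theta_0+iz\,dz$ on each cusp. The four boundary integrals are equal, so $\int_{C^\circ}d\sigma\neq0$.

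If all $U_m$ vanished, $\sigma$ would have the same integral over every closed horocycle around a fixed cusp. The bounded function $*d\sigma$ would then have mean zero on each of these horocycles. Long closed horocycles equidistribute \cite{Sa}, so this would give $\int_{C^\circ}d\sigma=0$.
\proofend

\begin{lemma}\label{lem-am}
If $a_m=0$, then $U_m=0$.
\end{lemma}

\noindent Proof.
Regard $u=U_m/V$ as a trace-free symmetric tensor on the hyperbolic base. By Proposition \ref{prop-JT}, for a circle-invariant variation $k=(\dot h,\dot V,\dot\theta)$ such that $\dot h$ and $\dot\alpha$ have compact support, $\int\langle U_m,\D k\rangle$ is a non-zero multiple of
\begin{equation}\label{pair}
\int\big(\langle u,\dot{\Ric}_0\rangle\mp\langle\dv u,\dot\alpha\rangle\big)\,d{\vol}_h,\qquad
V\dot\alpha=*d\dot\theta+\dot*\,d\theta-d\dot V .
\end{equation}
Varying $\dot\theta$ and $\dot V$, we see that $V^{-1}\dv u$ is closed and coclosed. Since it decays, it equals $b\,d\big(zK_1(|m|z)e^{im\cdot\zeta}\big)$ for some constant $b$. Now insert in \eqref{pair} the variation $k_m$, multiplied by a function of $z$ which passes from 0 to 1. Integration by parts shows that $a_m$ is a non-zero multiple of $b$ times the Wronskian of $I_1$ and $K_1$.

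So if $a_m=0$, then $\dv u=0$, that is,
\begin{equation}\label{div}
z\partial_xu_{1i}+z\partial_yu_{2i}+(\partial-3)u_{3i}=0,\qquad\partial:=z\partial_z .
\end{equation}
Varying $\dot h$ now gives the linearized Einstein equation $\nabla^*\nabla u=2u$ for $h$. We compare it with the equation $\nabla^*\nabla U_m=16U_m$ for $g_X$. Put $f=u_{33}$. By \eqref{conn} and \eqref{div}, the $33$-components of the two equations are
$$
(\partial^2-6\partial+8)f=|m|^2z^2f,\qquad(\partial^2-8\partial+12)f=|m|^2z^2f .
$$
Hence $\partial f=2f$, and $f=0$ since $f$ decays.

Pass to the universal cover and rotate so that $m$ points along the $x$-axis. Then \eqref{div} gives successively $u_{13}=0$ and $u_{11}=0$. So only $u_{12}$ and $u_{23}$ remain. It follows that $U_m$ is odd under the anti-holomorphic isometry which changes the signs of $y$ and $\theta_0$. Hence the $(0,1)$-form $\delta U_m$ also has type $(1,0)$, and so it vanishes. Then $12U_m=\nabla^*\nabla U_m=16U_m$.
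\proofend

\vsp\noindent
{\bf Proof of Theorem \ref{thm-four}.}
We use Proposition \ref{prop-H} (ii). The determinant modulo 3 defines a character $\nu$ of $\mathbf G(\mathbf Q)$ with values in $(\mathcal O/3)^\times/\pm1\simeq\langle\omega\rangle$. It is trivial on unipotent elements. It is non-trivial on the complex reflection which lifts the scalar $\omega$.

The cusp groups normally generate $\pi_1(X)$, because the lattices $v_j\mathcal O$ generate $\pi_1(\ol X)=\mathfrak h$. Also $\mathsf r$ lifts to a unipotent element. So the inverse image of $G_0$ in $\Gamma$ is generated by unipotent elements. After replacing $\nu$ by $\nu^{-1}$ if necessary, we therefore have $\nu(\gamma)\gamma_*U_X=U_X$ for all $\gamma\in\Gamma$.

By the Iwasawa decomposition, and since $\mathcal O$ has class number one, $\mathbf G(\mathbf A_f)=\mathbf G(\mathbf Q)\mathbf K$. So we can define a right $\mathbf K$-invariant function $g\mapsto U^g$ on $\mathbf G(\mathbf A_f)$, with values in sections over the ball, by $U^\gamma=\nu(\gamma)\gamma_*U_X$ for $\gamma\in\mathbf G(\mathbf Q)$. Hecke operators preserve the equivariance under $\mathbf G(\mathbf Q)$, the equation $\D^*U=0$, and the growth $O(z^2)$ at the cusps. By Theorem \ref{thm-obs} these properties determine the function up to a scalar. Hence it is a Hecke eigenfunction.

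Fix a shortest $m$, and let $\mathscr W(g)$ be the flux of $U^g$ against $k_m$, divided by the volume of the cusp cross-section over which it is computed. Then $\mathscr W$ is a Hecke eigenfunction. It transforms on the left by a character $\psi_m$ under the unipotent radical $\mathbf N$ of the cusp. If $\gamma\in\mathbf G(\mathbf Q)$ fixes the cusp and multiplies $d\zeta$ by $\lambda\in\mathcal O$, then $\mathscr W(\gamma)$ is a non-zero multiple of $a_{\ol\lambda m}$. As $\Lambda^*=\mathcal Om$, Lemmas \ref{lem-gen} and \ref{lem-am} show that $\mathscr W\not\equiv0$.

Suppose $\mathscr W(1)=0$. For each $p$ take a maximal torus of the stabilizer of the cusp whose apartment contains the vertex fixed by $\mathbf K_p$. By the Iwasawa decomposition, $\mathscr W$ is determined by its values on elements $t$ of the restricted product of these tori. The group $\mathbf N(\mathbf Q)\cap\mathbf K$ translates $\zeta$ exactly by $\Lambda$, and $m$ generates $\Lambda^*$ over $\mathcal O$. So $\psi_m$ is trivial on $t(\mathbf N\cap\mathbf K)t^{-1}$ only if $t$ is dominant, and $\mathscr W(t)=0$ for all other $t$.

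Let $t$ be dominant. By \cite[(4.4.4)]{BT}, $\mathbf Kt\mathbf K$ meets $\mathbf Nt'\mathbf K$ only for $t'\le t$, and it meets $\mathbf Nt\mathbf K$ in $(\mathbf N\cap\mathbf K)t\mathbf K$. So the eigenvalue equation for $\mathbf Kt\mathbf K$, evaluated at $1$, expresses a positive multiple of $\mathscr W(t)$ through $\mathscr W(1)$ and the values at dominant $t'<t$. By induction $\mathscr W\equiv0$, a contradiction. Hence $a_m\neq0$.
\proofend

\section{A construction of the self-dual metrics}
In this section we close up the cusps of $X$. The construction depends on a number $R$ which tends to infinity along a sequence. We put $s=\log R$, and $\varepsilon$ denotes any quantity which is $O(s^{-N})$ for every $N$. Each step respects the involution $\iota$, and all tensors on the resulting manifolds are taken to be $\iota$-invariant. We drop the index $j$ when we work in a single cusp.

\vsp\noindent
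$\bullet$ {\bf Step 1} (Choice of the slopes).
We choose primitive vectors $\gamma_j\in\Lambda\simeq v_j\mathcal O$ with the following properties.

\noindent(a) They form a $\mathbf Z$-basis of $\mathfrak h$.

\noindent(b) $|\gamma_0|=R$, and $R^2\le|\gamma_j|\le R^3$ for $j\ne0$.

\noindent(c) $\gamma_0/R$ converges to a prescribed unit complex number.

\noindent(d) The classes of the $\gamma_j$ in $\Lambda/2\Lambda$ do not depend on $R$.

For this, identify $\mathfrak h$ with $\mathcal O^2$ so that the $E_j$ have directions $(1,0)$, $(0,1)$, $(1,1)$, $(e,1)$, where $e$ is a unit. Take a long primitive $a\equiv1\bmod2$ whose argument is close to the required one, and complete it to a $\mathbf Z$-basis $a,b$ of $\mathcal O$. Adding a multiple of $a$ to $b$, we may assume $b\equiv\omega\bmod 2$ and $|b|\asymp|a|^{5/2}$. Then the vectors
$$(a,0),\qquad(0,b),\qquad(b,b),\qquad(e(a+b),a+b)$$
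have all the properties.

The four classes in (d) are not all equal. Indeed $\sum v_j\in2\mathfrak h$, so equality would contradict (a). Fix $j'$ with $\gamma_{j'}\not\equiv\gamma_0\bmod2\Lambda$.

\vsp\noindent
$\bullet$ {\bf Step 2} (Insertion of the monopoles).
Let $m_*$ be the length of the shortest vectors of $\Lambda^*$, and put $\tau(t)=2tK_1(m_*t)$. We define heights $t_j\asymp s$ by
\begin{equation}\label{heights}
\tau(t_0)=\lambda R^{-2},\qquad\tau(t_{j'})=\lambda'R^{-2},\qquad\tau(t_j)=R^{-3}\ \text{ otherwise}.
\end{equation}
Here $(\lambda,\lambda')$ ranges over a closed disc in $(0,\infty)^2$, to be fixed at the end. All estimates are uniform on this disc.

Let $P=(\gamma/2,t)\in T\times(0,\infty)$. Summing the Green's function $1/(e^{2\,{\rm dist}}-1)$ of hyperbolic space over the lifts of $P$, we obtain
\begin{equation}\label{V}
V=z_-^2+2zt\sum_{m\neq0}I_1(|m|z_-)K_1(|m|z_+)\,e^{-im\cdot(\zeta-\gamma/2)},
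\end{equation}
where $z_-=\min(z,t)$ and $z_+=\max(z,t)$. The sum is $O(s^Ne^{-c|z-t|})$ for $|z-t|\ge1$. Let $\rho$ be the minimum of 1 and the Euclidean distance to $P$. On $t/2\le z\le2t$ we have
\begin{equation}\label{Vest}
V\asymp t^2+t/\rho,\qquad|dV|_{\rm Eucl}\lesssim t/\rho^2 .
\end{equation}

Let $\theta$ be the connection with curvature $*dV$ such that $\theta-\theta_0$ has no radial part for $z<t$. By \cite{LB}, adding one point over $P$ to the circle bundle gives a smooth manifold $Y$, on which $Vh+V^{-1}\theta^2$ is a smooth self-dual metric. Let $g_Y$ be the metric \eqref{ansatz} multiplied by a conformal factor which equals $V/t^2$ near $P$ and 1 for $|z-t|\ge1$. Its curvature and each derivative of the curvature are $O(s^N)$.

For $z>t$, the connection $\theta$ converges exponentially to a flat connection $\theta_\infty$. If the monopole were placed at $\zeta=0$, the holonomy of $\theta_\infty$ would be a character of $\Lambda$ invariant under $\iota$ and $\omega$, hence trivial. Translating the monopole by $\gamma/2$ changes the holonomy along $\gamma'\in\Lambda$ by the integral of $d\theta_0$ over the parallelogram spanned by $\gamma/2$ and $\gamma'$. So $\theta_\infty$ has holonomy in $\{\pm1\}$, and its holonomy along $\gamma$ is trivial.

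\vsp\noindent
$\bullet$ {\bf Step 3} (Dehn filling).
In \eqref{hq} take $q=-\pi^2/\ol\gamma^{\,2}$. Put $r=-\log(|q|^{1/2}z)$ and $\vartheta_1+i\vartheta_2=2\pi\zeta/\gamma$. Then
$$h_q=dr^2+\sinh^2r\,d\vartheta_1^2+\cosh^2r\,d\vartheta_2^2 .$$
This closes up smoothly at $r=0$ to a hyperbolic solid torus with meridian $\gamma$, and $\theta_\infty$ extends over it. For a constant $V_\infty$, we call the conformally flat metric $g_q=h_q+V_\infty^{-2}\theta_\infty^2$ the {\em tube}. It differs from the flat cusp by $O(e^{-2r})$. A 3-torus acts on the tube isometrically, and here radial means invariant under this torus. Lemma \ref{lem-cusp} (ii) holds on the tube with the same proof. Near the core one applies the Poincar\'e inequality to the Lie derivatives along the generators of the torus action, whose $C^1$-norms there are $O(1/\mu)$.

\vsp\noindent
$\bullet$ {\bf Step 4} (The approximate solution).
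We first extend the tensors $k[p]$ across the monopole. The tensor $k_V$, multiplied by the conformal factor and taken modulo multiples of $g_Y$, is already smooth on $Y$. Its norm is $\lesssim1/V$.

\begin{lemma}\label{lem-ext}
Let $p$ be one of $1,i,z^2,iz^2$. There is a smooth tensor $\tilde k[p]$ on $Y\cap\{z\ge z_1\}$ with $\D\tilde k[p]=0$ and $|\tilde k[p]|\lesssim|p|$, whose derivatives are $O(s^N|p|)$. Up to $O(s^Ne^{-c|z-t|})$, it equals $k[p]$ for $z\le t-1$ and $k[p]+bk_V$ for $z\ge t+1$, where $b$ is a constant with $|b|\lesssim t|p(t)|$.
\end{lemma}

\noindent Proof.
The variation $\dot h$ underlying $k[p]$ preserves constant curvature. So on a ball of fixed Euclidean radius around $P$ it is the Lie derivative of $h$ along a vector field which vanishes at $P$. We subtract the Lie derivative along a cut-off of this field, so that $\dot h=0$ near $P$.

Outside the ball $\dot*\,dz=0$. So the 2-form $\dot*\,dV$ is smooth, and its Euclidean norm is $O(|p(t)|e^{-c|z-t|})$. We solve $d(*d\dot V+\dot*\,dV)=0$ by Fourier expansion, using the kernels in \eqref{V} for $m\ne0$. We choose the radial part of $\dot V$ so that it vanishes at $z=0$ and so that $\dot F=*d\dot V+\dot*\,dV$ has integral zero over the level tori. Then $|\dot V|\lesssim t|p(t)|$. Moreover $\dot V$ is exponentially close to zero below $P$, and to a constant $b$ above $P$.

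By $\iota$-invariance $\dot F$ has no radial part. Contracting its Fourier components with the corresponding vectors $m$, we get a primitive $\dot\theta=O(|p(t)|e^{-c|z-t|})$. The variation $(\dot h,\dot V,\dot\theta)$ is tangent to LeBrun's ansatz. Near $P$ it only adds a smooth harmonic function to $V$, so it defines a smooth variation of the conformal class of $g_Y$.
\proofend

\vsp
Define $\tilde k[qz^2]$ by linearity, and put $V_\infty=t^2+b$ with the corresponding constant $b$. Let $M$ be the closed manifold obtained from $X$ by replacing each cusp by $Y$, followed by the tube. We give $M$ the metric $g$ which equals
$$
g_X\ \text{ for }z\le z_1,\qquad g_Y+\tilde k[qz^2]\ \text{ for }2z_1\le z\le s^2,\qquad g_q\ \text{ for }z\ge2s^2,
$$
and which is interpolated by cut-off functions in between. Let $\chi(z)$ be the first of these functions, passing from 0 to 1 on $[z_1,2z_1]$. The second shortest vectors of $\Lambda^*$ have length $\sqrt3\,m_*$. Hence \eqref{heights} and \eqref{V} give
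\begin{equation}\label{err}
W^-(g)=\sum_j\D_{g_X}(\chi k^{(j)})+O(R^{-3})
\end{equation}
in $C^1$, where the sum is supported in $z_1\le z\le 2z_1$ and
$$k^{(j)}=k[q_jz^2]+\tau(t_j)\sum_{|m|=m_*}e^{im\cdot\gamma_j/2}\,k_m .$$
In particular $W^-(g)=O(R^{-2})$.

\vsp\noindent
$\bullet$ {\bf Step 5} (The linear estimate).
Let $w$ be a positive function on $M$ which is 1 away from the ends, and which on each end is a smoothing of $z^{2-2\beta}\min(z,t)^2$ at unit scale in $\log z$. Then $w\asymp z^{-2\beta}/\vol(z)$ away from the monopoles and the cores, and $\int_Mw\lesssim1$. Put $\|U\|^2=\int_M|U|^2/w$, and let $\|U\|_l$ be the same norm with $l$ derivatives included. Let $X_0$ be the compact part $\{z\le5z_1\}$, and put
$$[U]=\|\D^*U\|+\|U\|_{L^2(X_0)} .$$
Finally put $\ell=s^{1/3}$, and let $M'$ be the complement of the four slabs $|z-t|<2\ell$.

\begin{prop}\label{prop-est}
For large $R$ we have $\|U\|_{1,M'}\lesssim[U]$ and $\|U\|_2\lesssim s^N[U]$.
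\end{prop}

\noindent Proof.
Local elliptic estimates give $\|U\|_2\lesssim s^N(\|\D^*U\|+\|U\|)$. So it suffices to prove
\begin{align}
\|U\|_{1,M'}&\lesssim[U]+\varepsilon\|U\|_2,\label{e1}\\
\|U\|&\lesssim s^N\big([U]+\|U\|_{1,M'}\big)+\varepsilon\|U\|_2.\label{e2}
\end{align}
Up to errors $\varepsilon$, the metric $g$ is the cusp \eqref{cusp} for $z_1\le z\le t-\ell$ and the tube for $z\ge t+\ell$. On these two regions we decompose $U=U^{\rm rad}+U^\perp$.

{\em The non-radial part.} We cut off $U^\perp$ inside $X_0$ and on $\ell\le|z-t|\le\ell+1$. Then we apply Lemma \ref{lem-cusp} (ii), taking for $e^\phi$ a smoothing of $w^{-1/2}e^{-c\max(0,\,2\ell-|z-t|)}$. The terms from the second cut-off carry a factor $s^Ne^{-c\ell}=\varepsilon$. So $U^\perp$ satisfies \eqref{e1}.

{\em The radial part.} We continue the tensors of Lemma \ref{lem-ext} into the tube. The tensor $k_V$ is defined on the whole tube. The tensors $k[z^2]$ and $k[iz^2]$ are continued to $\{r\ge1\}$ by the derivatives of $g_q$ with respect to $q$. For $k[1]$ and $k[i]$ we use linear combinations of
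$$
\sinh^2r\,d\vartheta_1d\vartheta_2,\qquad\cosh^2r\,d\vartheta_2^2-\tfrac14\mathcal L_{\chi_1\partial_r}h_q ,
$$
where $\chi_1(r)$ vanishes near $0$ and equals 1 for $r\ge1$. These are bounded smooth infinitesimal deformations of the hyperbolic solid torus. We patch these continuations to the tensors on $Y$ over $s^2\le z\le2s^2$. This gives tensors $k$ with $\D k=O(\varepsilon)$. On the tube they are radial up to $\varepsilon$, and they agree with their models up to a relative error $O(e^{-2r})$. So Lemma \ref{lem-cusp} (i) holds for these tensors on $\{r\ge r_0\}$, where $r_0$ is a large constant.

Put $f=|\D^*U|+\varepsilon|U|$, and consider a level $z_0\ge4z_1$ in one of the two regions, with $r\ge r_0$. We estimate the six fluxes at $z_0$ by Green's formula.

For $k[1]$, $k[i]$ and $k_V$ we integrate over the compact set $\{z\ge z_0\}$, on which $|k|\lesssim|k(z_0)|$. For $k[z^2]$ and $k[iz^2]$ we cut off inside $X_0$ and integrate over $\{z\le z_0\}$. For $\mathcal L_{\partial_z}g$ we cut off the vector field $\partial_z$, and integrate over $[z_0/2,z_0]$ in the lower region and over $[z_0,2z_0]$ in the upper one. Altogether we obtain, at the level $z_0$,
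\begin{multline*}
\vol(z_0)\big(|U^{\rm rad}|+|\nabla U^{\rm rad}|\big)\\
\lesssim\int_{z\ge z_1}\min\Big(1,\frac{z^2}{z_0^2}\Big)f+\frac{[U]}{z_0^2}+\varepsilon\int_{z=z_0}(|U|+|\nabla U|).
\end{multline*}
Multiply this by $z_0^\beta$ and take the $L^2$-norm with respect to $d\log z_0$. The first term on the right becomes a convolution in $\log z$ with the kernel $e^{\beta y}\min(1,e^{-2y})$, which is integrable because $0<\beta<2$. By the inequalities of Young and Cauchy--Schwarz its norm is $\lesssim\|f\|$. This proves \eqref{e1} for $U^{\rm rad}$ on $\{r\ge r_0\}$.

Near the core, radial tensors lift to tensors on the product of hyperbolic 3-space and a line which are invariant under a fixed group, independent of $R$. Solutions of $\D^*U=0$ there are real analytic. So by compactness the $H^1$-norm of $U^{\rm rad}$ on $\{r\le r_0\}$ is bounded by its $L^2$-norm on $\{r_0\le r\le r_0+1\}$ together with that of $\D^*U^{\rm rad}$ on $\{r\le r_0+1\}$. This completes the proof of \eqref{e1}.

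{\em The slab.} It remains to show that $\|U\|\lesssim s^N\|\D_{g_Y}^*U\|$ when $U$ is supported in $|z-t|\le3\ell$, since \eqref{e2} then follows by a cut-off. By conformal covariance we may use the metric
$$\hat g=t^{-2}\big(V(|d\zeta|^2+dz^2)+z^2V^{-1}\theta^2\big).$$
For the opposite orientation it is scalar-flat K\"ahler \cite{LB}, with Ricci form $\pm d(\theta/V)$. So \eqref{Vest} gives $|\Ric|\lesssim1$ and $V|\Ric|\lesssim\rho^{-2}$. On the flat slab $T\times[t-3\ell,t+3\ell]$, functions $\phi$ with compact support satisfy the Hardy inequality $\int\rho^{-2}\phi^2\lesssim\ell^2\int|d\phi|^2$. Applying it to fibrewise $L^2$-norms, we get for $\hat g$ and every compactly supported tensor $S$
\begin{equation}\label{hardy}
\int|S|^2\lesssim\ell^2\int|\nabla S|^2,\qquad\int|\Ric||S|^2\lesssim t^{-2}\ell^2\int|\nabla S|^2 .
\end{equation}

Since $W^-$ and the scalar curvature vanish, the curvature of $\mathbb S^-$ and the anti-self-dual part of the curvature of $\mathbb S^+$ are both given by $\Ric$. As in \S2.2, the twisted Dirac operator sends $U$ to $\delta U$ and $\delta U$ to $\delta\delta U$. Its Weitzenb\"ock formula shows that $\nabla^*\nabla U$ is a contraction of $\nabla\delta U$, and that $\int|\nabla\delta U|^2\lesssim\int|\delta\delta U|^2+|\Ric||\nabla U|^2$. Together with Bochner's formula for $\nabla U$ this gives
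$$\int|\nabla^2U|^2\lesssim\int|\D^*U|^2+|\Ric||\nabla U|^2+|\Ric|^2|U|^2 .$$
By \eqref{hardy} the last two terms are $\lesssim t^{-2}\ell^4\int|\nabla^2U|^2$, so they can be absorbed. Hence $\int|U|^2\lesssim\ell^4\int|\D^*U|^2$, as required.
\proofend

\vsp
Choose a space $\Psi$ of smooth real sections supported in $X_0$ which is dual, under the $L^2$-pairing, to the real part of $\HH$. This is possible because elements of $\HH$ are real analytic. We claim that for large $R$
\begin{equation}\label{coer}
[U]\lesssim\|\D^*U\|\qquad\text{if }U\text{ is $L^2$-orthogonal to }\Psi .
\end{equation}
Otherwise there is a sequence of such $U$ with $R\to\infty$, $\|U\|_{L^2(X_0)}=1$ and $\|\D^*U\|\to0$. By the first estimate of Proposition \ref{prop-est}, a subsequence converges in $L^2_{\rm loc}(X)$ to a non-zero element of $\HH$ orthogonal to $\Psi$. This is impossible.

\vsp\noindent
$\bullet$ {\bf Step 6} (Solving the equation modulo the obstruction).
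Let $f$ be a section of $S^2_0\Lambda^-$. By Proposition \ref{prop-est} and \eqref{coer}, there is a unique $U\perp\Psi$ such that
$$\int w^{-1}\langle\D^*U,\D^*U'\rangle=\int\langle f,U'\rangle\qquad\text{for all }U'\perp\Psi .$$
Since $\int w\lesssim1$, it satisfies $\|U\|\lesssim s^N\sup|f|$. Put $\mathscr Pf=w^{-1}\D^*U$. Then $f-\D\mathscr Pf\in\Psi$, and testing against $\Psi$ shows that this element is $O(s^N\sup|f|)$.

We measure H\"older norms on local covers. These have bounded geometry away from the monopoles, and near the monopoles their geometry is bounded by powers of $s$. The mean square of $U/w$ over a region of unit length in $\log z$ is $\lesssim s^Nz^{2\beta}\|U\|^2$, and $z\le R^3$. The Schauder estimate for the elliptic operator $\D w^{-1}\D^*w$ therefore gives
$$\|\mathscr Pf\|_{C^{2,1/2}}\le R^{4\beta}\|f\|_{C^{0,1/2}} .$$

Write $W^-(g+k)=W^-(g)+\D k+Q(k)$, where $Q$ satisfies the usual quadratic estimates with constants $O(s^N)$. By the contraction principle, the equation $k=-\mathscr P(W^-(g)+Q(k))$ has a unique solution with $\|k\|_{C^{2,1/2}}\le R^{-2+5\beta}$. It depends continuously on $(\lambda,\lambda')$. It is smooth, since it has the form $w^{-1}\D^*U$ and the equation for $U$ is elliptic. We have $Q(k)=O(R^{-3})$ and
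\begin{equation}\label{red}
W^-(g+k)=f-\D\mathscr Pf\in\Psi,\qquad f=W^-(g)+Q(k).
\end{equation}

\vsp
We can now prove the main result.

\vsp\noindent
{\bf Proof of Theorem \ref{main}.}
If $\HH=0$, then $g+k$ is self-dual by \eqref{red}. Suppose $\HH\neq0$. Then $g+k$ is self-dual if and only if the complex number
$$\kappa=\int\langle U_X,W^-(g+k)\rangle$$
vanishes.

Let $U_1$ be the cut-off of $U_X$ at height $z\asymp\sqrt s$, regarded as a section on $M$. Then $\|\D^*U_1\|\to0$. Let $\tilde U$ minimize $\|\D^*\cdot\|$ among the sections with $\tilde U-U_1\perp\Psi$. By \eqref{coer} and Proposition \ref{prop-est}, $\tilde U\to U_X$ in $L^2(X_0)$ and $\|\tilde U\|\lesssim s^N$. By minimality $\int\langle\tilde U,\D\mathscr Pf\rangle=0$. Hence \eqref{red} and \eqref{err} give
$$\kappa=\int\langle\tilde U,f\rangle=-\sum_jB(U_X,k^{(j)})+o(R^{-2}).$$

We evaluate the sum. By Lemma \ref{lem-cusp} (i), applied to the real and imaginary parts of $z^2\Sigma^2$, the map $\mathsf b(q)=B(U_X,k[qz^2])$ is a real linear automorphism of $\mathbf C$. Among the three pairs $\pm m$ of shortest vectors, exactly one pair $\pm m_j$ has $e^{im\cdot\gamma_j/2}=1$, and the other two give $-1$. Therefore
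$$\sum_{|m|=m_*}e^{im\cdot\gamma_j/2}a_m=2(1-\omega-\omega^2)a_{m_j}=4a_{m_j}.$$
Put $q_*=\lim R^2q_0$. For $j\ne0$ we have $q_j=O(R^{-4})$. So, uniformly in $(\lambda,\lambda')$,
\begin{equation}\label{lim}
-R^2\kappa\longrightarrow\mathsf b(q_*)+4\lambda\,a_{m_0}+4\lambda'a_{m_{j'}} .
\end{equation}

Since $\gamma_{j'}\not\equiv\gamma_0\bmod2\Lambda$, we have $a_{m_{j'}}=\omega^{\pm1}a_{m_0}$. By Theorem \ref{thm-four} these two numbers are linearly independent over $\mathbf R$. By Step 1 (c) we may give $q_*$ any argument, and we choose it so that $-\mathsf b(q_*)$ is a positive multiple of $a_{m_0}+a_{m_{j'}}$. Then the right-hand side of \eqref{lim} is an invertible affine function of $(\lambda,\lambda')$, and its zero lies in $(0,\infty)^2$. Take the disc of Step 2 centered at this zero. For large $R$, the function $\kappa$ has winding number $\pm1$ on the boundary of the disc, so it vanishes at an interior point. At this point $g+k$ is self-dual.

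Next we determine the topology of $M$. Each of the four pieces $\{z\ge z_1\}$ is a circle bundle over a punctured solid torus, with one point added. So its Euler number is 1 and its fundamental group is $\mathbf Z$. Attaching it kills the circle fiber and $\gamma_j$. Killing the four fibers in $\pi_1(X)$ gives $\pi_1(\ol X)=\mathfrak h$. Hence $M$ is simply connected by Step 1 (a), and its Euler number is $1+4=5$.

The signature of $\ol X$ is $-1$ and $D_j^2=-1$, so $X$ has signature 3. Each attached piece has $b_1=b_2=1$, while its boundary has $b_1=2$, so its intersection form is zero. Thus $M$ has a positive definite intersection form of rank 3. By Freedman's theorem $M$ is homeomorphic to $3\mathbf P^2$.

As $R\to\infty$, the metrics $g+k$ converge to $g_X$ in $C^2$ on compact subsets of $X$. Since $X$ has finite volume, there is a compactly supported function $\phi$ on $X$ with $\int6|d\phi|^2-24\phi^2<0$. So for large $R$ the conformal Laplacian of $g+k$ has a negative eigenvalue, and the conformal class contains a metric of negative scalar curvature. Finally, $|W^+|$ is a non-zero constant on $X$. So the diameter of the conformally invariant pseudo-metric $|W^+|(g+k)$ tends to infinity with $R$, and we obtain infinitely many conformal classes.
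\proofend

\vsp\noindent
{\bf Proof of Corollary \ref{cor}.}
Let $Z$ be the twistor space and $S$ an effective divisor on it. Since $M$ is simply connected, the sum of $S$ and its conjugate is the zero divisor of a section of a positive power of $K_Z^{-1/2}$. There are no such sections when the scalar curvature is negative \cite{Ga}. So $Z$ has no divisors.

By Wall's theorem there is an $h$-cobordism between $M$ and $3\mathbf P^2$. The bundle $\Lambda^-$ of $M$ extends over it. Its restriction to $3\mathbf P^2$ is isomorphic to $\Lambda^-$, because the two have the same $w_2$ and $p_1$. The associated sphere bundle is a simply connected 7-dimensional $h$-cobordism, hence a product. This proves (i).

By \eqref{GB} no self-dual metric on $3\mathbf P^2$ is scalar-flat. So the sign of the first eigenvalue of the conformal Laplacian is locally constant on the moduli space. It is positive for the metrics of \cite{LB}, and negative for those of Theorem \ref{main}. This proves (ii).
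\proofend

\end{document}
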